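# Theta-vectors generate: global generation on noncommutative tori and the sharp density theorem for Gaussian Gabor frames

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schwarz computed the dimension $N$ of the space of theta-vectors in a basic module over a noncommutative torus. We prove that the complex structures for which the theta-vectors fail to generate the module form an analytic subset of the Siegel upper half-space. If the curvature is not proportional to a rational matrix, this subset is proper exactly when $N$ exceeds the rank of the module. As a consequence, in every dimension $n$ a fixed Gaussian generates a Gabor frame over almost every lattice of covolume less than $1$. This threshold is optimal. It improves the threshold $n!/n^n$ of Luef and Wang and solves a problem they posed.

## 1. Introduction

### 1.1 Setting

Fix $n\ge2$. For $z=(x,\xi)$ and $z'=(x',\xi')$ in $\mathbb R^{2n}$ put
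$$\rho(z)f(y)=e^{2\pi i\xi\cdot(y-x/2)}f(y-x),\qquad \sigma(z,z')=\xi\cdot x'-\xi'\cdot x .$$
Then $\rho(z)\rho(z')=e^{\pi i\sigma(z,z')}\rho(z+z')$ on $L^2=L^2(\mathbb R^n)$. Let $\mathcal S$ be the Schwartz space and $\mathfrak H_n$ the Siegel upper half-space, and put
$$\vartheta_\Omega(y)=\exp(\pi i\,y^T\Omega y),\qquad \Omega\in\mathfrak H_n .$$
Lattices in $\mathbb R^{2n}$ have full rank, and $|\Lambda|$ denotes the covolume of $\Lambda$.

Let $T_\theta$ be a smooth noncommutative $2n$-torus, with unitaries $U_k$, $k\in\mathbb Z^{2n}$. We consider $T_\theta$-modules
$$\mathcal E=\mathcal S\otimes\mathbb C^N,\qquad U_k=\rho(Ak)\otimes W_k,\qquad A\in GL(2n,\mathbb R),\quad W_k\in U(N), \tag{1}$$
and we put $\Lambda_{\mathcal E}=A\mathbb Z^{2n}$.

Schwarz's modules with nondegenerate constant curvature $[\nabla_\alpha,\nabla_\beta]=2\pi i\omega_{\alpha\beta}$ have this form. Indeed, they are sums of $N$ irreducible representations of these commutation relations [Sc]. So $\nabla_\alpha=d\rho(b_\alpha)\otimes1$ for a basis with $\sigma(b_\alpha,b_\beta)=\omega_{\alpha\beta}$. Define $A$ by $\sigma(b_\alpha,Ae_\beta)=\delta_{\alpha\beta}$. The Leibniz rule and Schur's lemma then give (1).

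The matrix of $\sigma$ on $\Lambda_{\mathcal E}$ is $-\omega^{-1}$. The rank of $\mathcal E$, meaning the trace of its $K_0$-class [Ri], is
$$\operatorname{rk}\mathcal E=N|\Lambda_{\mathcal E}|=N/|\operatorname{Pf}\omega| .$$

Schwarz's main theorem says that a complex structure on $\mathcal E$ has nonzero holomorphic vectors only when it is positive. Positive structures are parametrized by $\Omega\in\mathfrak H_n$. The holomorphic vectors, called *theta-vectors*, then form the $N$-dimensional space $\vartheta_\Omega\otimes\mathbb C^N$.

We ask when the theta-vectors *generate* $\mathcal E$. This is the noncommutative form of base-point freeness. By the dictionary of Luef [Lu] and Luef–Manin [LM], recalled in Proposition 2.2, they generate exactly when the Gabor system
$$\mathcal G(\Omega,\Lambda)=\{\rho(\lambda)\vartheta_\Omega\}_{\lambda\in\Lambda},\qquad \Lambda=\Lambda_{\mathcal E},$$
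is a frame. This means that $\sum_\lambda|\langle f,\rho(\lambda)\vartheta_\Omega\rangle|^2\asymp\|f\|^2$ on $L^2$. Put
$$Z(\Lambda)=\{\Omega\in\mathfrak H_n:\ \mathcal G(\Omega,\Lambda)\text{ is not a frame}\}.$$

### 1.2 Previous results

For two-dimensional tori ($n=1$) the holomorphic theory was developed by Polishchuk and Schwarz [PS]. In that case $\mathcal G(\Omega,\Lambda)$ is a frame if and only if $|\Lambda|<1$, by Lyubarskii [Ly], Seip [Se] and Seip–Wallstén [SW].

For $n\ge2$ the condition $|\Lambda|<1$ is necessary but not sufficient. The best results known to me are the following.

* **Generic lattices.** Luef and Wang [LW] proved that $\mathcal G(\Omega,\Lambda)$ is a frame if $|\Lambda|<n!/n^n$ and the pair $(\Omega,\Lambda)$ is "transcendental". For fixed $\Omega$, the latter condition holds for almost every $\Lambda$. See also [LTW]. Problem A of [LW] asks for a necessary and sufficient covolume criterion valid for almost all lattices. Conjecture A there (we refer to the arXiv version) proposes $n!/n^n$ as the exact threshold for transcendental pairs.
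* **Special lattices.** Particular families are treated in [G11, GL, RUZ]. For the lattice $(\mathbb Z\oplus\frac12\mathbb Z)^2$, [LW] shows that $Z(\Lambda)$ lies in a proper analytic subset.
* **Arbitrary Schwartz windows.** The lattices admitting a frame with *some* Schwartz window have been classified [JL, ETV, DLT, CKP]. These results do not provide Gaussian windows.

### 1.3 New results

**Theorem 1.** *Let $\mathcal E$ be a module (1). The set of $\Omega$ for which the theta-vectors do not generate $\mathcal E$ over $T_\theta$ is a closed complex-analytic subset of $\mathfrak H_n$. If the curvature $\omega$ is not a real multiple of a rational matrix, this subset is proper if and only if $N>\operatorname{rk}\mathcal E$.*

We prove a more precise statement that includes rational curvature. Call $\Lambda$ *projectively rational* if $\sigma|_{\Lambda\times\Lambda}$ is a real multiple of a rational form, and *projectively irrational* otherwise.

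In the first case, the Frobenius normal form gives a basis $e_1,\dots,e_n,f_1,\dots,f_n$ of $\Lambda$ with
$$\sigma(e_i,e_j)=\sigma(f_i,f_j)=0,\qquad\sigma(e_i,f_j)=t_i\delta_{ij},\qquad t_i>0,\quad t_{i+1}/t_i\in\mathbb Z. \tag{2}$$
The $t_i$ are uniquely determined, and $|\Lambda|=t_1\cdots t_n$. We put
$$\varepsilon(\Lambda)=t_1+t_1t_2+\dots+t_1\cdots t_{n-1}.$$
In the projectively irrational case we put $\varepsilon(\Lambda)=0$.

**Theorem 2.**

1. *For every lattice $\Lambda$, the set $Z(\Lambda)$ is a closed complex-analytic subset of $\mathfrak H_n$.*
2. *If $|\Lambda|+\varepsilon(\Lambda)<1$, then $Z(\Lambda)\ne\mathfrak H_n$. In particular, $Z(\Lambda)$ is nowhere dense and has measure zero.*
3. *For each $c<1$, the lattices of covolume $c$ with $Z(\Lambda)=\mathfrak H_n$ form finitely many orbits of $Sp(2n,\mathbb R)$.*

The strict inequality in part 2 cannot be relaxed to $\le$. The exceptions in part 3 do occur for every $c\in[1/n,1)$. Both facts are shown in §7.

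**Theorem 3.** *Fix $\Omega\in\mathfrak H_n$. For Lebesgue-almost every $A\in GL(2n,\mathbb R)$, the following hold for all dilates $\Gamma=t\Lambda$, $t>0$, of $\Lambda=A\mathbb Z^{2n}$.*

* *$\mathcal G(\Omega,\Gamma)$ is a frame if and only if $|\Gamma|<1$.*
* *$\mathcal G(\Omega,\Gamma)$ is complete in $L^2$ if and only if $|\Gamma|\le1$.*
* *$\mathcal G(\Omega,\Gamma)$ is a Riesz sequence if and only if $|\Gamma|>1$.*

*The same holds for each fixed projectively irrational $\Lambda$ and all $\Omega$ outside a countable union of proper analytic subsets of $\mathfrak H_n$.*

Theorem 3 replaces the exponentially small constant $n!/n^n$ by the optimal constant $1$. It solves Problem A of [LW] and shows that the threshold proposed in Conjecture A is incorrect.

The Gram operator of $\mathcal G(\Omega,\Gamma)$ is twisted convolution by Manin's quantum theta function, up to normalization [LM]. So Theorem 3 also decides when that function is invertible, for almost every lattice.

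We do not describe $Z(\Lambda)$ explicitly. In particular, we do not decide whether *every* transcendental pair of covolume less than $1$ gives a frame.

**Method.** If $\mathcal G(\Omega,\Lambda)$ is not a frame, then for $s>1$ the span of $\mathcal G(\Omega,s\Lambda)$ has von Neumann codimension bounded below. We show that the jump loci of this codimension are analytic, by applying Siu's theorem to a Fuglede–Kadison determinant (§§3–4). It then suffices to find one good $\Omega$, which is an arithmetic problem about Pfaffians (§5).

## 2. Preliminaries

### 2.1 Quoted results

Facts (F1)–(F3) are standard; see [Fo, G01].

**(F1)** Moyal's identity holds: $\int|\langle f,\rho(z)h\rangle|^2dz=\|f\|^2\|h\|^2$. The smooth vectors of $\rho$ are the Schwartz functions, and $\langle f,\rho(z)h\rangle$ decreases rapidly for $f,h\in\mathcal S$. For $h\in\mathcal S$, the synthesis operator
$$D_{h}=D_{h,\Lambda}:\ell^2(\Lambda)\to L^2,\qquad \delta_\lambda\mapsto\rho(\lambda)h,$$
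satisfies $\|D_h\|^2\le\sum_\lambda|\langle h,\rho(\lambda)h\rangle|$ by Schur's test. Hence $h\mapsto D_h$ is linear and continuous from $\mathcal S$ to the operator norm.

**(F2)** For $\gamma\in Sp(2n,\mathbb R)$ there is a unitary $V_\gamma$ with $V_\gamma\rho(z)V_\gamma^{-1}=\rho(\gamma z)$ and $V_\gamma\vartheta_\Omega\in\mathbb C\,\vartheta_{\gamma\cdot\Omega}$. Here $\gamma\cdot\Omega$ is a smooth transitive action on $\mathfrak H_n$. Thus $\mathcal G(\Omega,\Lambda)$ and $\mathcal G(\gamma\cdot\Omega,\gamma\Lambda)$ are unitarily equivalent up to a scalar.

**(F3)** Let $g=2^{n/4}\vartheta_{iI}$, and identify $(x,\xi)$ with $x-i\xi\in\mathbb C^n$. For an entire function $F$ put $u_F(z)=|F(z)|e^{-\pi|z|^2/2}$, and let $\mathcal F^p=\{F:u_F\in L^p(\mathbb C^n)\}$. The Bargmann transform $f\mapsto F$ is unitary from $L^2$ onto $\mathcal F^2$, and $|\langle f,\rho(z)g\rangle|=u_F(z)$. The translate
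$$F_a(z)=F(z+a)e^{-\pi z\cdot\bar a-\pi|a|^2/2}$$
satisfies $u_{F_a}(z)=u_F(z+a)$.

**(F4)** $\mathcal G(iI,\Lambda)$ is a frame if and only if no nonzero $F\in\mathcal F^\infty$ vanishes on $\Lambda$ ([G07]; [GL, Prop. 2.1]).

**(F5)** Let $\Lambda^\circ=\{z:\sigma(z,\Lambda)\subset\mathbb Z\}$, so that $|\Lambda^\circ|=1/|\Lambda|$. Then $\mathcal G(\Omega,\Lambda)$ is a Riesz sequence if and only if $\mathcal G(\Omega,\Lambda^\circ)$ is a frame. This is the duality principle; see [GK].

**(F6)** Let $\varphi\not\equiv-\infty$ be plurisubharmonic on a connected complex manifold, with Lelong numbers $\nu(\varphi,x)=\liminf_{y\to x}\varphi(y)/\log|y-x|$. For each $c>0$ the set $\{x:\nu(\varphi,x)\ge c\}$ is a closed analytic subset (Siu [Si]). Also, any intersection of closed analytic subsets is analytic [Ch].

### 2.2 Dilations

The next lemma uses classical dilation and compactness arguments going back to Beurling; compare [Se].

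**Lemma 2.1.** *Let $\Omega\in\mathfrak H_n$ and let $\Lambda$ be a lattice.*

(a) *If $\Omega\in Z(\Lambda)$ and $s>1$, there are a unit vector $f\perp\mathcal G(\Omega,s\Lambda)$ and a point $a\in\mathbb R^{2n}$ with*
$$|\langle f,\rho(a)\vartheta_\Omega\rangle|^2\ge\tfrac12(1-s^{-2})^n\|\vartheta_\Omega\|^2 .$$

(b) *If $\mathcal G(\Omega,\Lambda)$ is a frame, so is $\mathcal G(\Omega,t\Lambda)$ for $0<t<1$.*

(c) *The set of $A\in GL(2n,\mathbb R)$ for which $\mathcal G(\Omega,A\mathbb Z^{2n})$ is a frame is open.*

(d) *$\mathcal G(\Omega,k^{-1}\Lambda)$ is a frame for all large integers $k$.*

*Proof.* By (F2) we may assume $\Omega=iI$.

(a) By (F4) there is an entire $F$ vanishing on $\Lambda$ with $\sup u_F=1$. Choose $a$ with $u_F(a/s)^2\ge\frac12$. Put $\kappa=1-s^{-2}$ and
$$G(z)=F(z/s)\exp(\pi\kappa\, z\cdot\bar a-\pi\kappa|a|^2/2).$$
Then $u_G(z)=u_F(z/s)e^{-\pi\kappa|z-a|^2/2}$. So $G$ vanishes on $s\Lambda$, $\|G\|_{\mathcal F^2}^2\le\kappa^{-n}$, and $u_G(a)^2\ge\frac12$. Normalize $G$ and apply (F3).

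(b) Otherwise (a), applied to $t\Lambda$ with $s=1/t$, would show that $\mathcal G(\Omega,\Lambda)$ is incomplete.

(c), (d) Let $\Lambda_j$ be lattices with covering radii at most $R$, none of which gives a frame. Choose $F_j$ vanishing on $\Lambda_j$ with $\sup u_{F_j}=1$. After a translation by an element of $\Lambda_j$, we have $u_{F_j}\ge\frac12$ at some point of the ball $|z|\le R$. By Montel's theorem, a subsequence converges locally uniformly to a nonzero $F\in\mathcal F^\infty$.

If $\Lambda_j=A_j\mathbb Z^{2n}$ and $A_j\to A$ in $GL(2n,\mathbb R)$, then $F$ vanishes on $A\mathbb Z^{2n}$. With (F4) this proves (c). If $\Lambda_j=k_j^{-1}\Lambda$ and $k_j\to\infty$, then $F$ vanishes everywhere, which is a contradiction. This proves (d). ∎

Taking coset representatives of $k^{-1}\Lambda/\Lambda$ in (d), we obtain for every lattice $\Lambda$ functions $g_1,\dots,g_m\in\mathcal S$ such that
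$$\{\rho(\lambda)g_i:\lambda\in\Lambda,\ 1\le i\le m\}\ \text{ is a frame.}\tag{3}$$

### 2.3 Generators and frames

The following is essentially contained in [Lu]. We include a proof for the modules (1).

**Proposition 2.2.** *The space $\vartheta_\Omega\otimes\mathbb C^N$ generates $\mathcal E$ over $T_\theta$ if and only if $\mathcal G(\Omega,\Lambda_{\mathcal E})$ is a frame.*

*Proof.* Write $\vartheta=\vartheta_\Omega$ and $\Lambda=\Lambda_{\mathcal E}$. Since the $W_k$ are unitary, the submodule generated by the theta-vectors consists of the sums $\sum_\lambda\rho(\lambda)\vartheta\otimes v_\lambda$ with $v_\lambda\in\mathbb C^N$ rapidly decreasing. Generation is therefore equivalent to the following statement:
$$\text{every }f\in\mathcal S\text{ equals }\sum_\lambda c_\lambda\rho(\lambda)\vartheta\text{ for some rapidly decreasing }c.\tag{4}$$
Such a series converges in $\mathcal S$.

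Assume (4), and expand each $g_i$ from (3) with coefficients $c^{(i)}$. Then $\|D_{g_i}^*f\|\le\|c^{(i)}\|_{\ell^1}\|D_\vartheta^*f\|$ for all $f\in L^2$. This gives a lower frame bound for $\vartheta$.

Conversely, put $Q_h=D_hD_h^*$ and assume that $Q_\vartheta$ is invertible. By (F1), the operator $\rho(z)Q_\vartheta\rho(z)^{-1}=Q_{\rho(z)\vartheta}$ is a norm-smooth function of $z$. Let $h=Q_\vartheta^{-1}\vartheta$. Then $\rho(z)h=Q_{\rho(z)\vartheta}^{-1}\rho(z)\vartheta$ is smooth in $z$, so $h\in\mathcal S$. The expansion $f=\sum_\lambda\langle f,\rho(\lambda)h\rangle\rho(\lambda)\vartheta$ now gives (4). ∎

## 3. Analytic semicontinuity of von Neumann dimension

**Theorem 3.1.** *Let $M$ be a von Neumann algebra with a faithful normal finite trace $\tau$. Let $X$ be a connected complex manifold and let $T:X\to M$ be norm-holomorphic. Let $K(x)$ be the projection onto $\ker T(x)$. Then for every real $c$ the set*
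$$X_c=\{x\in X:\tau(K(x))\ge c\}$$
*is a closed analytic subset of $X$.*

No Fredholm or closed-range hypothesis is made.

*Proof.* By (F6), it suffices to find, for each $x_0\notin X_c$, a closed analytic subset of $X$ that contains $X_c$ and omits $x_0$.

**Step 1: an invertible perturbation.** Since $M$ is finite, we can write $T(x_0)=u|T(x_0)|$ with $u\in M$ unitary. By normality there is $a>0$ such that the spectral projection $e=\mathbf 1_{[0,a]}(|T(x_0)|)$ has $\tau(e)<c$. Put
$$c'=c-\tau(e)>0,\qquad S(x)=T(x)+ue .$$
Then $S(x_0)=u(|T(x_0)|+e)$ is invertible. For $x_1\in X_c$, the projection $p=K(x_1)\wedge(1-e)$ satisfies
$$S(x_1)p=0,\qquad \tau(p)\ge\tau(K(x_1))-\tau(e)\ge c'.\tag{5}$$

**Step 2: a plurisubharmonic function.** This step is Brown's subharmonicity of the logarithm of the Fuglede–Kadison determinant [Br]. For $\eta>0$, the function $\varphi_\eta=\frac12\tau\log(S^*S+\eta)$ is smooth on $X$.

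Restrict to a holomorphic disc with coordinate $w$, and put $S'=\partial_wS$ and $R=(S^*S+\eta)^{-1}$. Then $2\partial_w\varphi_\eta=\tau(RS^*S')$, and
$$2\partial_{\bar w}\partial_w\varphi_\eta=\tau\big(R\,S'^*(1-SRS^*)S'\big)=\eta\,\tau\big(R\,S'^*(SS^*+\eta)^{-1}S'\big)\ge0 .$$
So the decreasing limit $\varphi=\lim_{\eta\downarrow0}\varphi_\eta$ is plurisubharmonic. It is bounded near $x_0$, because $S(x_0)$ is invertible. Hence $\varphi\not\equiv-\infty$ and $\nu(\varphi,x_0)=0$.

**Step 3: Lelong numbers.** Let $x_1\in X_c$ and let $p$ be as in (5). In a small coordinate ball about $x_1$, put $r=|x-x_1|<1$. There $\|S(x)\|\le C$ and $\|S(x)p\|\le Cr$ for some constant $C$. Therefore
$$S(x)^*S(x)\le2C^2r^2\,p+2C^2(1-p).$$
Add $\eta$ to both sides, use operator monotonicity of the logarithm, take traces, and let $\eta\downarrow0$. This gives
$$\varphi(x)\le\tau(p)\log r+O(1)\le c'\log r+O(1).$$
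Thus $\nu(\varphi,x_1)\ge c'$.

By Siu's theorem, $\{x:\nu(\varphi,x)\ge c'\}$ is the required analytic set. ∎

## 4. The set $Z(\Lambda)$ is analytic

### 4.1 Dimension

We recall the standard dimension theory for a lattice $\Gamma$. Let $\Gamma$ act projectively on $L^2\oplus\ell^2(\Gamma)$ by
$$\pi(\lambda)=\rho(\lambda)\oplus L(\lambda),\qquad L(\lambda)\delta_\mu=e^{\pi i\sigma(\lambda,\mu)}\delta_{\lambda+\mu}.$$
Let $M$ be the commutant of $\pi(\Gamma)$. Every $D_{h,\Gamma}$ intertwines $L$ and $\rho$.

Take a frame (3) for $\Gamma$. Its frame operator $Q$ commutes with $\rho(\Gamma)$. Put $h_i=Q^{-1/2}g_i$ for $1\le i\le m$, and $h_0=\delta_0$. Then $\{\pi(\lambda)h_i\}$ is a Parseval frame of $L^2\oplus\ell^2(\Gamma)$. The functional
$$\tau(T)=\sum_{i=0}^m\langle Th_i,h_i\rangle$$
on $M$ is positive, normal and faithful. It is a trace, because
$$\tau(T^*T)=\sum_{i,j,\lambda}|\langle Th_i,\pi(\lambda)h_j\rangle|^2=\sum_{i,j,\lambda}|\langle \pi(-\lambda)h_i,T^*h_j\rangle|^2=\tau(TT^*).$$

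For a closed invariant subspace $V$ with projection $P_V$, put $\dim_\Gamma V=\tau(P_V)$. Then
$$\dim_\Gamma\ell^2(\Gamma)=1,\qquad\dim_\Gamma L^2=|\Gamma| .$$
To see the second equality, take a unit vector $f\in L^2$. Integrate the identity $\sum_{i\ge1,\lambda}|\langle f,\rho(z+\lambda)h_i\rangle|^2=1$ over a fundamental domain of $\Gamma$, and use Moyal's identity.

For an invariant subspace $V\subset L^2$, $h\in\mathcal S$ and $a\in\mathbb R^{2n}$, we have
$$\|P_V\rho(a)h\|^2=\sum_{i\ge1,\lambda}|\langle\rho(-\lambda)\rho(a)h,P_Vh_i\rangle|^2=\sum_{i\ge1}\|D_h^*\rho(a)^*P_Vh_i\|^2\le\|D_h\|^2\dim_\Gamma V.\tag{6}$$

Write $D_{\Omega,\Gamma}=D_{\vartheta_\Omega,\Gamma}$, and define the *defect*
$$\operatorname{def}_\Gamma(\Omega)=\dim_\Gamma\ker D_{\Omega,\Gamma}^* .$$
It vanishes if and only if $\mathcal G(\Omega,\Gamma)$ is complete. By polar decomposition, $(\ker D_{\Omega,\Gamma})^\perp$ and the closure of the range of $D_{\Omega,\Gamma}$ have equal dimension. Hence
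$$\operatorname{def}_\Gamma(\Omega)=|\Gamma|-1+\dim_\Gamma\ker D_{\Omega,\Gamma}.\tag{7}$$
Together with Lemma 2.1(c), this recovers the known necessary conditions:
$$\text{complete}\ \Longrightarrow\ |\Gamma|\le1,\qquad\qquad\text{frame}\ \Longrightarrow\ |\Gamma|<1.\tag{8}$$

### 4.2 Proof of Theorem 2(1)

The map $\Omega\mapsto\vartheta_\Omega$ is holomorphic into $\mathcal S$. By (F1), the formula $T(\Omega)(f,c)=(D_{\Omega,\Gamma}c,0)$ therefore defines a holomorphic map $\mathfrak H_n\to M$. The kernel of $T(\Omega)$ is $L^2\oplus\ker D_{\Omega,\Gamma}$, which has dimension $1+\operatorname{def}_\Gamma(\Omega)$ by (7). By Theorem 3.1, all the sets $\{\operatorname{def}_\Gamma\ge c\}$ are closed and analytic.

Let $U$ be a nonempty relatively compact open subset of $\mathfrak H_n$. For $s>1$ put
$$B_s=\sup_{\Omega\in U}\frac{\|D_{\Omega,s\Lambda}\|^2}{\|\vartheta_\Omega\|^2}<\infty,\qquad c_s=\frac{(1-s^{-2})^n}{2B_s}>0 .$$
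We claim that
$$Z(\Lambda)\cap U=\bigcap_{s>1}\{\Omega\in U:\operatorname{def}_{s\Lambda}(\Omega)\ge c_s\}.\tag{9}$$

If $\Omega\in Z(\Lambda)\cap U$, then Lemma 2.1(a) and inequality (6), with $V=\ker D^*_{\Omega,s\Lambda}$, give $\operatorname{def}_{s\Lambda}(\Omega)\ge c_s$ for every $s>1$.

If $\Omega\notin Z(\Lambda)$, then by Lemma 2.1(c) the system $\mathcal G(\Omega,s\Lambda)$ is a frame for some $s>1$. For this $s$ we have $\operatorname{def}_{s\Lambda}(\Omega)=0<c_s$.

This proves (9). Its right side is closed and analytic in $U$ by (F6), and such sets $U$ cover $\mathfrak H_n$. ∎

## 5. Finding one Gaussian frame

For an ordered basis $v_1,\dots,v_{2n}$ of $\Lambda$, put $p_0=1$ and
$$L_j=\mathbb Zv_1+\dots+\mathbb Zv_{2j},\qquad p_j=\big|\operatorname{Pf}\big(\sigma(v_a,v_b)\big)_{1\le a,b\le2j}\big| .$$
Thus $p_n=|\Lambda|$.

### 5.1 A criterion

The following induction is in the spirit of Gröchenig's treatment of complex lattices [G11] and of Ito's use of flags of abelian subvarieties [It].

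**Proposition 5.1.** *If $\Lambda$ has a basis with $1>p_1>p_2>\dots>p_n$, then $Z(\Lambda)\ne\mathfrak H_n$.*

*Proof.* Since $p_j>0$, the real span $E_j$ of $L_j$ is symplectic. The $\sigma$-orthogonal complements of $E_{j-1}$ in $E_j$, for $1\le j\le n$, are mutually $\sigma$-orthogonal symplectic planes. Some $\gamma\in Sp(2n,\mathbb R)$ maps them, in order, onto the coordinate lines of $\mathbb C^n$. By (F2) we may replace $\Lambda$ by $\gamma\Lambda$.

Now $L_j$ is a lattice of covolume $p_j$ in $\mathbb C^j=\mathbb C^j\times\{0\}$. Its projection to the $j$-th coordinate is a lattice $\Delta_j\subset\mathbb C$ of covolume $p_j/p_{j-1}<1$.

If a nonzero function in $\mathcal F^\infty(\mathbb C)$ vanishes on a lattice of covolume $v$, then Jensen's formula gives $\pi R^2/(2v)\le\pi R^2/2+o(R^2)$ as $R\to\infty$, so $v\ge1$. Hence each $\Delta_j$ is a uniqueness set for $\mathcal F^\infty(\mathbb C)$.

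We show by induction that $L_j$ is a uniqueness set for $\mathcal F^\infty(\mathbb C^j)$. The case $j=1$ has just been proved. Let $j\ge2$, and let $F\in\mathcal F^\infty(\mathbb C^j)$ vanish on $L_j$. For $\lambda\in L_j$, the restriction of the translate $F_\lambda$ to $\mathbb C^{j-1}$ lies in $\mathcal F^\infty(\mathbb C^{j-1})$ and vanishes on $L_{j-1}$. It is therefore zero. So $F$ vanishes on $\mathbb C^{j-1}\times\Delta_j$. For each fixed $z'\in\mathbb C^{j-1}$, the function $F(z',\cdot)\in\mathcal F^\infty(\mathbb C)$ then vanishes on $\Delta_j$. Hence $F=0$.

Taking $j=n$ and applying (F4) gives $iI\notin Z(\Lambda)$. ∎

### 5.2 Projectively rational lattices

**Lemma 5.2.** *Let $\Lambda$ be as in (2), and let $a_1,\dots,a_n$ be positive integers with $a_n=1$. Then $\Lambda$ has a basis with $p_j=a_j\,t_1\cdots t_j$ for all $j$.*

*Proof.* Put $u_1=\sum_ia_ie_i$, and $u_j=e_{j-1}$ for $2\le j\le n$. Since $a_n=1$, the vectors $u_1,f_1,u_2,f_2,\dots,u_n,f_n$ form a basis. For this basis, $p_j=|\det(\sigma(u_a,f_b))_{a,b\le j}|$.

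The first row of this matrix is $(a_1t_1,\dots,a_jt_j)$. For $a\ge2$, the only nonzero entry of row $a$ is $t_{a-1}$, in column $a-1$. So the determinant is $\pm a_jt_1\cdots t_j$. ∎

### 5.3 Projectively irrational lattices

Call a real multilinear form on a free abelian group of finite rank *projectively irrational* if it is not a real multiple of a rational form. Equivalently, two of its values are linearly independent over $\mathbb Q$.

**Lemma 5.3.** *Let $\ell$ be a projectively irrational linear form on $\mathbb Z^m$, where $m\ge3$. Let $P$ be a nonzero homogeneous polynomial on $\mathbb R^m$, and let $I$ be a nonempty open interval. Then some primitive vector $v$ satisfies $\ell(v)\in I$ and $P(v)\ne0$.*

*Proof.* Order the standard basis so that $\ell(e_1)$ and $\ell(e_2)$ are independent over $\mathbb Q$. Let $H=\mathbb Ze_1+\dots+\mathbb Ze_{m-1}$. Then $\ell(H)$ is dense in $\mathbb R$, so we can choose $v_0\in e_m+H$ with $\ell(v_0)\in I$.

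For every $\eta>0$, the set $H_\eta=\{w\in H:|\ell(w)|<\eta\}$ generates $H$. Indeed, it contains some $w_0$ with $\ell(w_0)\ne0$, and every element of $H$ can be moved into $H_\eta$ by adding a multiple of $w_0$. So $H_\eta$ contains linearly independent vectors $w_1,\dots,w_{m-1}$.

Consider the grid of points $v_0+\sum_ik_iw_i$, with integers $0\le k_i\le\deg P$. These points are primitive, since their last coordinate is $1$. If $\eta$ is small, $\ell$ maps all of them into $I$. By homogeneity, $P$ is not identically zero on the affine hyperplane $x_m=1$. So it cannot vanish on the whole grid. ∎

**Lemma 5.4.** *Let $\alpha$ be a projectively irrational alternating $k$-form on $\mathbb Z^m$, and let $1\le r<k$. There is a nonzero polynomial $P(x_1,\dots,x_r)$, homogeneous in each $x_i$ and depending only on $x_1\wedge\dots\wedge x_r$, with the following property. If $x_1,\dots,x_r\in\mathbb Z^m$ and $P(x_1,\dots,x_r)\ne0$, then the form $\alpha(x_1,\dots,x_r,\cdot,\dots,\cdot)$ is projectively irrational.*

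*Proof.* Write $\alpha=\sum_ic_i\alpha_i$, where the real numbers $c_i$ are independent over $\mathbb Q$ and the $\alpha_i$ are rational alternating forms. By hypothesis we may assume that $\alpha_1$ and $\alpha_2$ are linearly independent. For $x=(x_1,\dots,x_{k-1})$ put
$$R(x,y,y')=\alpha_1(x,y)\alpha_2(x,y')-\alpha_1(x,y')\alpha_2(x,y).$$

If $R$ were identically zero, the rational function $\alpha_1/\alpha_2$ would be independent of its last vector argument. It is symmetric in its $k$ arguments, so it would be constant. This contradicts the independence of $\alpha_1$ and $\alpha_2$.

Hence we can fix integer vectors $x_{r+1},\dots,x_{k-1},y,y'$ so that $R$ remains a nonzero polynomial $P$ in $x_1,\dots,x_r$. At integer points where $P\ne0$, the numbers $\alpha(x,y)$ and $\alpha(x,y')$ are independent over $\mathbb Q$. ∎

**Lemma 5.5.** *Let $b$ be a nondegenerate, projectively irrational alternating $2$-form on $\mathbb Z^{2n}$, where $n\ge3$. Then $b\wedge b$ is projectively irrational.*

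*Proof.* Suppose not. Then the Lie algebra
$$\mathfrak g=\{Y\in\mathfrak{gl}(2n,\mathbb R):Y\cdot(b\wedge b)=0\}$$
is defined by rational linear equations. We have $Y\cdot(b\wedge b)=2\,b\wedge(Y\cdot b)$, and multiplication by $b$ is injective on $2$-forms when $n\ge3$. So $\mathfrak g=\mathfrak{sp}(b)$.

The space of $\mathfrak g$-invariant $2$-forms is therefore the line $\mathbb Rb$. Since $\mathfrak g$ has a rational basis, this line is defined by rational equations. This contradicts the hypothesis on $b$. ∎

**Proposition 5.6.** *Let $b$ be a nondegenerate, projectively irrational alternating $2$-form on $L=\mathbb Z^{2n}$, where $n\ge2$. Let $I_1,\dots,I_{n-1}\subset(0,\infty)$ be nonempty open intervals. Then $L$ has a basis whose Pfaffians with respect to $b$ satisfy $p_j\in I_j$ for $1\le j<n$.*

*Proof.* We use induction on $n$. Let $P_1(u)$ be the polynomial given by Lemma 5.4 for $b$ and $r=1$. If $n\ge3$, let $P_2(u,v)$ be the polynomial for $b\wedge b$ and $r=2$, which exists by Lemma 5.5. If $n=2$, let $P_2=1$.

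Choose $u\in L$ with $P_1(u)\ne0$ and $P_2(u,\cdot)\not\equiv0$. By homogeneity we may take $u$ primitive. Both $b(u,\cdot)$ and $P_2(u,\cdot)$ descend to $L/\mathbb Zu$, which has rank at least $3$. Lemma 5.3 gives $v\in L$ such that $u,v$ extend to a basis of $L$ and
$$p_1=b(u,v)\in I_1,\qquad P_2(u,v)\ne0 .$$
This proves the case $n=2$.

Let $n\ge3$, and put $L'=L/(\mathbb Zu+\mathbb Zv)$. Identify $L'\otimes\mathbb R$ with the $b$-orthogonal complement of $u$ and $v$. Then $b$ induces a nondegenerate form $b'$ on $L'$, and
$$\operatorname{Pf}_b(u,v,x_1,\dots,x_{2j})=p_1\operatorname{Pf}_{b'}(x_1,\dots,x_{2j}).$$
In particular, $b'$ is a nonzero multiple of $(b\wedge b)(u,v,\cdot,\cdot)$, so it is projectively irrational. Apply the induction hypothesis to $(L',b')$ and the intervals $p_1^{-1}I_2,\dots,p_1^{-1}I_{n-1}$. Lift the resulting basis to $L$ and place it after $u,v$. ∎

## 6. Proofs of the main theorems

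### 6.1 Theorem 2(2)

Suppose first that $\Lambda$ is projectively irrational and $|\Lambda|<1$. Choose disjoint open intervals $I_1>I_2>\dots>I_{n-1}$ inside $(|\Lambda|,1)$. Propositions 5.6 and 5.1 give $Z(\Lambda)\ne\mathfrak H_n$.

Now suppose that $\Lambda$ is projectively rational. Put $a_n=1$, and $a_{j-1}=\lfloor t_ja_j\rfloor+1$ for $j=n,\dots,2$. The basis of Lemma 5.2 satisfies
$$p_j<p_{j-1}\le p_j+t_1\cdots t_{j-1}\qquad(2\le j\le n).$$
Hence $p_1\le|\Lambda|+\varepsilon(\Lambda)<1$, and Proposition 5.1 applies.

Since $\mathfrak H_n$ is connected, a proper closed analytic subset is nowhere dense and has measure zero. ∎

### 6.2 Theorem 2(3)

By part 2, an exceptional lattice is projectively rational. Let $q=t_n/t_1$. If $t_1\cdots t_n\le1$ and $1\le j<n$, then
$$(t_1\cdots t_j)^n\le\frac{(t_1\cdots t_j)^n}{(t_1\cdots t_n)^j}=\prod_{i\le j<l}\frac{t_i}{t_l}\le\frac1q.\tag{10}$$
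So $\varepsilon(\Lambda)\le(n-1)q^{-1/n}$. By part 2, an exceptional lattice of covolume $c$ must have
$$q\le\Big(\frac{n-1}{1-c}\Big)^n .$$
This leaves finitely many possibilities for the integers $t_i/t_1$. Together with $c$, these integers determine the $t_i$, and hence the symplectic orbit of $\Lambda$. ∎

### 6.3 Theorem 1

By Proposition 2.2, the set in question is $Z(\Lambda_{\mathcal E})$. The lattice $\Lambda_{\mathcal E}$ is projectively irrational exactly when $\omega$ is not a real multiple of a rational matrix. The inequality $N>\operatorname{rk}\mathcal E$ means $|\Lambda_{\mathcal E}|<1$. Now apply Theorem 2 and (8). ∎

### 6.4 The critical covolume

**Lemma 6.1.** *Suppose that $|\Gamma|=1$ and that $\mathcal G(\Omega,t\Gamma)$ is a frame for all $0<t<1$. Then $\mathcal G(\Omega,\Gamma)$ is complete.*

*Proof.* By (F2) we may take the window to be $g$. Identify $\ell^2(t\Gamma)$ with $\ell^2(\Gamma)$, and put $D_t=D_{g,t\Gamma}$ and $G_t=D_t^*D_t$. The matrix of $G_t$ is
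$$G_t(\lambda,\mu)=\langle\rho(t\mu)g,\rho(t\lambda)g\rangle=\exp\Big(-t^2\big[\pi i\sigma(\lambda,\mu)+\tfrac\pi2|\lambda-\mu|^2\big]\Big).$$

Fix $t<1$ and put $r=\sqrt{1-t^2}$. Define an isometry $J:\ell^2(\Gamma)\to\ell^2(\Gamma)\otimes L^2$ by $J\delta_\mu=\delta_\mu\otimes\rho(r\mu)g$. The map $\Phi(T)=J^*(T\otimes1)J$ is positive and unital. It multiplies matrices entrywise by $G_r$. So it preserves diagonal entries, and $\Phi(G_t)=G_1$.

Let $P$ be the projection onto $(\ker D_t)^\perp$. Since $D_t$ is surjective, we have $G_t\ge aP$ for some $a>0$. By (7), $\langle P\delta_0,\delta_0\rangle=|t\Gamma|=t^{2n}$. The operator $Y=1-\Phi(P)$ therefore satisfies
$$0\le Y\le1,\qquad\langle Y\delta_0,\delta_0\rangle=1-t^{2n},\qquad G_1\ge a(1-Y).$$

If $c\in\ker D_1$, the last inequality gives $Yc=c$. Hence
$$|c_0|^2=|\langle c,Y\delta_0\rangle|^2\le(1-t^{2n})\|c\|^2 .$$
Letting $t\uparrow1$ gives $\delta_0\perp\ker D_1$, that is, $\dim_\Gamma\ker D_1=0$. By (7) the defect vanishes. ∎

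### 6.5 Theorem 3

Consider the following condition on a pair $(\Omega,\Lambda)$.

> $(*)$ For every rational $t>0$ and each $\Gamma\in\{t\Lambda,\,t\Lambda^\circ\}$ with $|\Gamma|<1$, the system $\mathcal G(\Omega,\Gamma)$ is a frame.

By Lemma 2.1(b), this condition extends to all real $t>0$. The three equivalences of Theorem 3 then follow from (8), Lemma 6.1 and (F5), since $(t\Lambda)^\circ=t^{-1}\Lambda^\circ$. It remains to verify $(*)$ in the two situations of the theorem.

**Fixed lattice.** If $\Lambda$ is projectively irrational, so is $\Lambda^\circ$, because in dual bases their matrices of $\sigma$ are inverse to each other up to sign. By Theorem 2, condition $(*)$ excludes only countably many proper analytic subsets of $\mathfrak H_n$.

**Fixed $\Omega$.** Let
$$\mathcal B=\{A\in GL(2n,\mathbb R):|\det A|<1,\ \Omega\in Z(A\mathbb Z^{2n})\}.$$
This is a Borel set by Lemma 2.1(c). We show that it is null.

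For almost every $A$, the lattice $A\mathbb Z^{2n}$ is projectively irrational. Indeed, each nontrivial rational linear relation between $\sigma(Ae_1,Ae_2)$ and $\sigma(Ae_1,Ae_3)$ is a nontrivial polynomial equation in $A$.

Fix such an $A$, and consider the set $\{\gamma\in Sp(2n,\mathbb R):\gamma A\in\mathcal B\}$. It is empty if $|\det A|\ge1$. Otherwise, by (F2), it is the inverse image of the null set $Z(A\mathbb Z^{2n})$ under the submersion $\gamma\mapsto\gamma^{-1}\cdot\Omega$. In both cases it has Haar measure zero. By Tonelli's theorem,
$$\int_{Sp(2n,\mathbb R)}\operatorname{Leb}(\gamma^{-1}\mathcal B)\,d\gamma=0 .$$
Since $\det\gamma=1$, the integrand is the constant $\operatorname{Leb}(\mathcal B)$. So $\mathcal B$ is null.

Finally, $(A\mathbb Z^{2n})^\circ=J_0A^{-T}\mathbb Z^{2n}$, where $J_0$ is the matrix of $\sigma$. The maps $A\mapsto tA$ and $A\mapsto tJ_0A^{-T}$ are diffeomorphisms of $GL(2n,\mathbb R)$. Hence $(*)$ fails only on a countable union of null sets. ∎

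## 7. Two complements

### 7.1 Sharpness in the rational case

Let $d$ be a positive integer and let $\Lambda_d=\frac1d\mathbb Z\times\mathbb Z^{2n-1}$. Its invariants are $(t_1,\dots,t_n)=(1/d,1,\dots,1)$, so
$$|\Lambda_d|+\varepsilon(\Lambda_d)=n/d .$$
Theorem 2 gives $Z(\Lambda_d)\ne\mathfrak H_n$ for $d>n$.

For $d\le n$ we have $Z(\Lambda_d)=\mathfrak H_n$. This is a special case of the obstruction in [DLT, CKP], and it has a short direct proof. Let $\Theta(w,\Omega)$ be Riemann's theta function. Then
$$\sum_{k\in\mathbb Z^n}(\rho(x,\xi)\vartheta_\Omega)(k)=e^{\pi i(x^T\Omega x-\xi\cdot x)}\,\Theta(\xi-\Omega x,\Omega).$$
The theta divisor is ample on the $n$-dimensional abelian variety $\mathbb C^n/(\mathbb Z^n+\Omega\mathbb Z^n)$. So any $d\le n$ of its translates have a common point.

Since $[\Lambda_d:\mathbb Z^{2n}]=d$, there is therefore a point $a$ such that the nonzero tempered distribution $f\mapsto\sum_k(\rho(a)f)(k)$ annihilates $\mathcal G(\Omega,\Lambda_d)$. Thus (4) fails, and the system is not a frame.

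So the criterion of Theorem 2(2) is exact on this family. By Lemma 2.1(b), we also have $Z(s\Lambda_n)=\mathfrak H_n$ for every $s\ge1$. This gives an exceptional lattice of each covolume in $[1/n,1)$.

Taking $s^2$ irrational shows that in Theorem 1 it is not enough to assume that $\omega$ has an irrational entry.

### 7.2 Abelian varieties

Let $\beta(X,L)$ be the basepoint-freeness threshold of Jiang and Pareschi. Let $\beta(D)$ be its infimum over polarized abelian varieties of type $D=(d_1,\dots,d_n)$, and put $\chi=d_1\cdots d_n$. We use three facts from [It, Lemma 2.1]:

* $\beta(X,L)\ge\chi^{-1/n}$;
* on an elliptic curve, $\beta=1/\deg L$;
* if $Y\subset X$ is an abelian subvariety of codimension one, then $\beta(X,L)\le\max\{\beta(Y,L|_Y),\ \chi(L|_Y)/\chi(L)\}$.

**Corollary 7.1.** *For all positive integers $a_0,\dots,a_n$ with $a_0=a_n=1$,*
$$\beta(D)\le\max_{1\le j\le n}\frac{a_{j-1}}{d_ja_j}.$$
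*Consequently $1\le\chi^{1/n}\beta(D)\le1+(d_1/d_n)^{1/n}$.*

The first inequality is the one asked for in [It, §4], where it is proved for $D=(1,\dots,1,d)$.

*Proof.* Apply Lemma 5.2 with $t_i=d_i$, and put the flag in standard position as in the proof of Proposition 5.1. That step needs only $p_j>0$. The standard Hermitian form has imaginary part $\pm\sigma$, so it defines a polarization of type $D$ on $\mathbb C^n/\Lambda$. Its restriction to the abelian subvariety $\mathbb C^j/L_j$ has Euler characteristic $p_j=a_jd_1\cdots d_j$. The quoted facts give $\beta(D)\le\max_j p_{j-1}/p_j$, which is the first inequality.

For the second, take $a_j=\lceil\chi^{j/n}/(d_1\cdots d_j)\rceil$. Inequality (10), applied to $t_i=d_i\chi^{-1/n}$, gives $1\le p_j\chi^{-j/n}\le1+(d_1/d_n)^{1/n}$ for all $j$. Hence $p_{j-1}/p_j\le\chi^{-1/n}\big(1+(d_1/d_n)^{1/n}\big)$. ∎
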